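# Excluding a forest: an approximation dichotomy for Independent Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every forest $H$, Maximum Independent Set in $H$-free graphs can be approximated within $n^{o(1)}$ in deterministic quasi-polynomial time. If $H$ contains a cycle, some factor $n^{\Omega(1)}$ is known to be hard. Under a standard complexity assumption, this determines exactly which classes with finitely many forbidden induced subgraphs admit a subpolynomial approximation in quasi-polynomial time. Our ratio is $\alpha(G)^{O(\log\log\log n/\log\log n)}$. For most trees, the exponent is optimal up to the factor $\log\log\log n$.

## 1. Introduction

A graph is *$H$-free* if it has no induced copy of $H$. In general graphs, Maximum Independent Set (MIS) is NP-hard to approximate within $n^{1-\varepsilon}$ [16]. Dvořák, Feldmann, Rai and Rzążewski [8] and Bonnet, Thomassé, Tran and Watrigant [5] asked how much better one can do in $H$-free graphs.

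### Previous results

* **$H$ contains a cycle.** For every finite family $\mathcal F$ containing no forest, there is $\mu>0$ such that an $n^\mu$-approximation in $\mathcal F$-free graphs is NP-hard under randomized reductions [5]. Bonnet [4] improved the exponents and obtained the tight exponent $1/2$ for triangles.
* **Every component of $H$ is a path or a subdivided claw.** MIS can be solved exactly in quasi-polynomial time [9]. For every other $H$ it is APX-hard [1, 15].
* **Stars and brooms.** Constant factors are achievable in polynomial time for stars [13], and in subexponential time for brooms [2].
* **Arbitrary forests, with bounded clique number.** Nguyen, Scott and Seymour [14] proved that such graphs have independent sets of size $n^{1-o(1)}$. Bierbaumer and Bucić [3] improved this to $n/(\log n)^{O(1)}$.

This leaves general forests with unrestricted clique number. To our knowledge, no subpolynomial approximation in quasi-polynomial time was known for them. The results of [3, 14] do not extend to a bound of the form $\alpha\ge n^{1-o(1)}/\omega$. For example, the $s$-th lexicographic power of $C_5$ is $P_5$-free and has $n=5^s$ but $\alpha\omega=4^s$.

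### New results

Logarithms are to base 2, and implicit constants depend only on $H$.

**Theorem 1.** For every forest $H$ there is a deterministic algorithm with the following property. Given an $n$-vertex $H$-free graph $G$ and an integer $m$ with $\max(4,\log n)\le m\le n$, it runs in time $2^{O(m\log^4 n)}$ and returns an independent set of size at least
$$\alpha(G)^{\,1-O(\log\log m/\log m)}.$$

Taking $m=\lceil\log n\rceil$ gives ratio $\alpha(G)^{O(\log\log\log n/\log\log n)}$ in time $2^{O(\log^5 n)}$. For fixed $0<\varepsilon<1$, taking $m=\lceil n^{\varepsilon/2}\rceil$ gives ratio $(\log n)^{O(1/\varepsilon)}$ in time $2^{o(n^\varepsilon)}$.

**Corollary 2 (dichotomy).** Assume that NP is not contained in randomized quasi-polynomial time. For a finite family $\mathcal F$ of graphs, MIS in $\mathcal F$-free graphs has a quasi-polynomial-time $n^{o(1)}$-approximation if and only if $\mathcal F$ contains a forest.

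The product construction used in [8] shows that our ratio is close to optimal.

**Proposition 3.** Suppose that some component of the forest $H$ has four leaves with pairwise distinct neighbours. Then MIS in $H$-free graphs has no deterministic quasi-polynomial-time $n^{o(1/\log\log n)}$-approximation, unless $\mathrm{NP}\subseteq\bigcap_{\varepsilon>0}\mathrm{DTIME}(2^{n^\varepsilon})$.

Like the exact dichotomy of [9], ours concerns quasi-polynomial time. We do not settle the conjecture of [5] that every $H$-free class has a polynomial-time $n^{1-\varepsilon}$-approximation.

### Outline of the proof

Given a fractional solution, we cover a large part of its weight by disjoint *cells*, each inside a neighbourhood. The cells cut any independent set into parts. Section 2 shows that many vertices have neighbours in only a few parts, once a light exceptional set is ignored. We can therefore choose the parts in different cells independently, at a small loss.

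In each cell we guess a sample of its part. This reduces by a factor $m$ the number of neighbours that a surviving vertex can have in that part. After about $\log_m\alpha(G)$ such levels, a greedy algorithm suffices.

There are too many cells to enumerate the guesses jointly, so we draw them from a linear program. The cells depend on the fractional solution, so these programs cannot be written down in advance. Section 3 generates them recursively.

Several ingredients come from earlier work. Lemma 7 adapts the tree-growing argument of [14]. Sampling an independent set to remove vertices with many neighbours in it is used in [7]. The round-or-cut method goes back to [6], and nested ellipsoid computations appear in [12]. The main new steps are the cell theorem and the certificates that make the recursion work without a bound on the clique number.

**Notation.** We write $N(v)$ and $N[v]$ for open and closed neighbourhoods, and $N[F]=\bigcup_{v\in F}N[v]$. For a vector $x$, let $x(U)=\sum_{v\in U}x_v$. The indicator of a statement $P$ is $[P]$.

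## 2. The cell theorem

For a graph with positive vertex weights $x$, define
$$e(U)=\sum_{v\in U}x_v\,x(N(v)\cap U).$$
Deleting $v$ from $U$ decreases $e(U)$ by $2x_v\,x(N(v)\cap U)$.

**Theorem 4.** For every forest $H$ there is an integer $c$ with the following property. Let $0<\theta\le1/2$ and $L\ge\theta^{-c}$. Let $G$ be an $H$-free graph on at most $n$ vertices, with positive weights $x$ of total $M>0$. Suppose that
$$x(N[v])\le D\quad\text{for every }v,\qquad e(V(G))\ge\theta DM.$$
With $n^{O(\log n)}$ arithmetic operations, one can compute a family $\mathcal C$ of disjoint vertex sets, called *cells*, a family $\mathcal B$ of $n^{O(\log n)}$ vertex sets with $\emptyset\in\mathcal B$, and a vertex set $\operatorname{tame}(B)$ for each $B\in\mathcal B$, such that:

* **(C1)** Each cell $C$ lies in $N(u_C)$ for some vertex $u_C$, and $x(C)\ge D/L$. The cells have total weight at least $M/L$. Each $B\in\mathcal B$ has $x(B)\le LD$.
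* **(C2)** If $v\in\operatorname{tame}(B)$, then every independent subset of $N(v)\setminus B$ meets at most $L$ cells.
* **(C3)** For every cell $C$ and every independent set $R\subseteq C$, some $B\in\mathcal B$ satisfies $C\subseteq B$ and $|R\cap\operatorname{tame}(B)|\ge|R|/2$.

Put $d=|V(H)|+1$. Let $T_i$ be the rooted tree of depth $i$ in which every vertex of depth less than $i$ has $d$ children, and put $t=|V(T_d)|$. The forest $H$ is an induced subgraph of $T_d$, so $G$ is $T_d$-free.

Throughout this section, graphs are $T_d$-free and closed neighbourhoods have weight at most $D$.

### 2.1 Dense pieces

**Lemma 5.** Suppose that $x(N(v))\ge\beta D$ for every vertex of a nonempty graph, where $0<\beta\le 1$. Put $\gamma=\beta/(2dt^2)$. In polynomial time one can find a set $A$ with
$$x(A)\le\gamma^{-2d}D,\qquad e(A)\ge(\gamma D)^2.$$

*Proof.* Consider the random walk with transition probabilities $P(u,v)=x_v/x(N(u))$ for $v\in N(u)$. It is reversible, with stationary distribution proportional to $x_u\,x(N(u))$.

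Define a random homomorphism $\phi$ from $T_d$ as follows. Map the root according to the stationary distribution, and map each child by an independent step from the image of its parent. By reversibility, the image of every path in $T_d$ is a stationary walk.

The map $\phi$ is never an induced embedding. So there are always distinct nonadjacent $a,b\in V(T_d)$ with $\phi(b)\in N[\phi(a)]$. Averaging over the fewer than $t^2$ pairs gives a vertex $v$ and an integer $2\le k\le2d$ such that
$$P^k(v,N[v])>1/t^2.$$

Put $\eta=1/(2dt^2)$, and define
$$S_0=N[v],\qquad S_{j+1}=\{u:P(u,S_j)\ge\eta\}.$$
By induction, $u\notin S_j$ implies $P^j(u,S_0)\le j\eta$. Hence $v\in S_k$.

Every $u\in S_{j+1}$ has $x(N(u)\cap S_j)\ge\gamma D$. Double counting gives $\gamma D\,x(S_{j+1})\le D\,x(S_j)$, so $x(S_j)\le\gamma^{-j}D$.

Take $A=S_{k-1}\cup S_{k-2}$. Its weight is at most $2\gamma^{1-2d}D\le\gamma^{-2d}D$. Since $v\in S_k$, we have $x(S_{k-1})\ge\gamma D$, and therefore
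$$e(A)\ge\gamma D\,x(S_{k-1})\ge(\gamma D)^2.$$
To find $A$, try all $v$ and $k$. ∎

**Lemma 6.** Under the hypotheses of Theorem 4, put $\delta=(\theta/(8dt^2))^{2d+3}$. In polynomial time one can find disjoint sets, called *pieces*, such that each piece $A$ has $x(A)\le D/\delta$, and
$$\sum_A e(A)\ge\delta DM.$$

*Proof.* Put $\beta=\theta/4$, so that $\delta=\gamma^{2d+3}$. Repeat the following until no vertices remain. If some vertex has open neighbourhood of weight less than $\beta D$ in the remaining graph, discard it. Otherwise, remove a piece given by Lemma 5.

The discards decrease $e$ by at most $2\beta DM$ in total. Removing a piece $A$ decreases it by at most $2Dx(A)$. Initially $e\ge4\beta DM$, so the pieces have total weight at least $\beta M\ge\gamma M$. Each piece satisfies $e(A)\ge\gamma^{2d+2}Dx(A)$, and the lemma follows. ∎

### 2.2 Growing trees

Put $q=\lceil32t\ln(2n)\rceil$. Each sequence of $q$ vertices defines a *basic set*, consisting of the vertices $v$ for which at least $q/(8t)$ terms of the sequence lie in $N[v]$. We use three facts.

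1. Every basic set has weight at most $8tD$, by double counting.
2. Every closed neighbourhood is basic, by taking a constant sequence.
3. For every nonempty set $R$, some basic set contains all $v$ with $|N[v]\cap R|\ge|R|/(4t)$.

For the third fact, sample the sequence uniformly from $R$. By Chernoff's bound, each such $v$ is missed with probability at most $e^{-q/(32t)}\le1/(2n)$.

A *$k$-zone* is a union of at most $k$ basic sets, possibly none. It has weight at most $8tkD$. For constant $k$ there are $n^{O(\log n)}$ such zones.

We say that $v$ *has an $i$-tree avoiding $Z$* if there is an induced copy of $T_i$ rooted at $v$ whose other vertices all lie outside $Z$. The root may lie in $Z$.

**Lemma 7.** Let $0\le i<d$, and suppose that $u$ has no $(i+1)$-tree avoiding a $k$-zone $Z$. Let $R\subseteq N(u)\setminus Z$ be independent, with $|R|\ge4d$. Then there is a $(k+2t)$-zone $B\supseteq N[u]$ such that at least half the vertices of $R$ have no $i$-tree avoiding $B$.

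*Proof.* Let $B_0$ be the union of $Z$, $N[u]$, and a basic set given by fact 3 for $R$.

Choose trees one at a time for as long as possible. If $F$ is the set of vertices already used, the next tree must be an $i$-tree rooted in $R\setminus N[F]$ and avoiding $B_0\cup N[F]$. Any $d$ such trees, together with $u$, would form an $(i+1)$-tree avoiding $Z$. So the process stops with fewer than $d$ trees, and then $|F|<t$.

The closed neighbourhood of a chosen root meets $R$ only in that root. Every other vertex of $F$ lies outside $B_0$, so its closed neighbourhood contains fewer than $|R|/(4t)$ vertices of $R$. Thus
$$|R\cap N[F]|\le d+|R|/4\le|R|/2.$$
The set $B=B_0\cup N[F]$ is a $(k+2t)$-zone. Since the process has stopped, no vertex of $R\setminus N[F]$ has an $i$-tree avoiding $B$. ∎

### 2.3 Proof of Theorem 4

Take the pieces from Lemma 6, and write $A(v)$ for the piece containing $v$. For a subset $U$ of their union and $v\in U$, put
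$$N_U(v)=N(v)\cap A(v)\cap U,\qquad f(U)=\sum_A e(A\cap U).$$
Set $\rho=\delta/(2d+5)$ and $k_i=4t(d-i)$. Consider the following property of $U$.

> $(P_i)$ For every $v\in U$ and every $k_i$-zone $Z$, if $x(N_U(v)\setminus Z)\ge\rho D$, then $v$ has an $i$-tree avoiding $Z$.

The tree may use any vertices of $G$. Thus $(P_i)$ passes to subsets of $U$, and $(P_0)$ always holds.

**Construction.** Start with $U$ equal to the union of the pieces. For $i=0,\dots,d$, perform the following round.

1. While some $v\in U$ has $x(N_U(v))<2\rho D$, delete $v$. Call the resulting set $U_i$.
2. If $i<d$, then while some pair $(u,Z)$ violates $(P_{i+1})$, remove $N_U(u)\setminus Z$ from $U$. Call each removed set a *cell of round $i$*.

By construction, $U_i$ satisfies $(P_i)$.

We claim that the cells of some round have total weight at least $\rho M$. Suppose not. Over all rounds, step 1 decreases $f$ by at most $4\rho DM$, and step 2 decreases it by at most $2d\rho DM$. Initially $f\ge(2d+5)\rho DM$, so $U_d\ne\emptyset$. Applying $(P_d)$ with $Z=\emptyset$ now gives an induced $T_d$, a contradiction.

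Fix such a round $i$, and let $\mathcal C$ be its cells. Let $\mathcal B$ be the family of $(k_{i+1}+2t)$-zones, and define
$$\operatorname{tame}(B)=\{v: v\text{ has no }(i+1)\text{-tree avoiding }B\}.$$
All these objects can be computed by enumeration in the stated time. We verify the three conclusions with
$$L_0=\frac{16tk_0}{\delta\rho^2}$$
in place of $L$. This suffices, because $L_0\le\theta^{-c}$ for a suitable $c=c(H)$.

**(C1).** Each cell lies in a neighbourhood and has weight at least $\rho D$. The cells have total weight at least $\rho M$. Each $B\in\mathcal B$ has weight at most $8tk_0D$.

**(C2).** Let $v\in\operatorname{tame}(B)$. Suppose that an independent subset of $N(v)\setminus B$ meets cells in $s\ge4d$ different pieces. Choose from it a set $Y\subseteq U_i$ with one vertex in each of these pieces.

Apply Lemma 7 to $v$, $B$ and $Y$. It gives a $k_i$-zone $B'$ such that at least $s/2$ vertices $y\in Y$ have no $i$-tree avoiding $B'$. For each such $y$, property $(P_i)$ and the definition of $U_i$ give
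$$x(N_{U_i}(y)\setminus B')<\rho D,\qquad x(N_{U_i}(y))\ge2\rho D.$$
Hence $x(B'\cap A(y))\ge\rho D$. These pieces are disjoint, so
$$s\rho D/2\le x(B')\le8tk_0D.$$
Thus $s\le16tk_0/\rho$, and this bound also holds when $s<4d$. Each piece contains at most $1/(\delta\rho)$ cells, which proves (C2).

**(C3).** Let $C$ be the cell produced by $(u,Z)$, and let $R\subseteq C$ be independent.

If $|R|<4d$, take $B=N[u]\cup N[R]$. It belongs to $\mathcal B$ because $4d\le2t$. Every vertex of $R$ is tame for $B$, since it has no neighbour outside $B$.

If $|R|\ge4d$, Lemma 7 gives $B\in\mathcal B$ with $C\subseteq N[u]\subseteq B$ such that at least half the vertices of $R$ have no $i$-tree avoiding $B$. These vertices have no $(i+1)$-tree avoiding $B$ either. ∎

## 3. The algorithm

We use the ellipsoid method in the following standard form [11, Chapter 6].

**Round-or-cut.** Suppose we have an explicit system of rational linear inequalities and a subroutine. Given a solution of the system, the subroutine either announces success or returns a violated inequality of encoding length at most $\varphi$. Then one can either reach success, or collect returned inequalities that make the system infeasible. The number of calls, the additional time, and the encoding lengths of the queried points are polynomial in $\varphi$ and the size of the system.

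Fix $G$, $n$ and $m$ as in Theorem 1, and write $V=V(G)$. With $c$ from Theorem 4, set
$$\sigma=\frac1{\lceil\log m\rceil},\qquad L=(8/\sigma)^c.$$
Fix an integer $h=O(m\log^2 n)$ large enough that $h\ge m\ln(2n|\mathcal B|)$ in every application of Theorem 4. Finally, set
$$\kappa=320L^3(h+1)^\sigma.$$
Since $m\ge\log n$, we have $h=O(m^3)$. Hence $(h+1)^\sigma=O(1)$ and $\kappa=(\log m)^{O(1)}$.

### 3.1 Refutations

For $W\subseteq V$ and an integer $\ell\ge0$, define
$$\mathcal I_\ell(W)=\{I\subseteq W: I\text{ is independent and }|I\cap N(v)|\le m^\ell\text{ for all }v\in W\}.$$
This family is closed under taking subsets and contains all singletons of $W$.

Let $x\in\mathbb Q_{\ge0}^V$ have support $W$. An *$\ell$-refutation of $x$* is a pair of vectors $w,\lambda\in\{0,\dots,2n\}^V$, supported on $W$, such that
$$w(I)\le\lambda(N[I])\quad\text{for all }I\in\mathcal I_\ell(W),\qquad w\cdot x>2\lambda(V).\tag{1}$$

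A refutation shows that $x$ is not a convex combination of members of $\mathcal I_\ell(W)$. It also rules out every nonnegative combination in which, for each $v\in W$, the sets meeting $N[v]$ have total coefficient at most 2. Our recursion needs this stronger conclusion.

If $0\le x'\le x$, then a refutation of $x'$ is also a refutation of $x$. To see this, apply (1) to the intersection of $I$ with the support of $x'$.

**Proposition 8.** There is a procedure $\mathrm{Round}(x,D,\ell)$ with the following guarantee. Suppose that $D\ge1$ and that $x(N[v])\le D$ for every $v$ in the support of $x$. Then the procedure returns either an $\ell$-refutation of $x$, or an independent set of size at least
$$\frac{x(V)}{D^\sigma\kappa^{\ell+1}}.\tag{2}$$

### 3.2 Proof of Proposition 8

We use induction on $\ell$. Throughout, $W$ is the support of the current vector $x$.

Suppose first that $\ell=0$. If some $v\in W$ has $x(N[v])>2$, return the refutation $w=\mathbf 1_{N[v]\cap W}$, $\lambda=\mathbf 1_{\{v\}}$. Otherwise, return a maximal independent set of $G[W]$. It dominates $W$, so its size is at least $x(V)/2$.

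Now let $\ell\ge1$.

#### Step 1. Preprocessing

If some $x_v>2$, return the refutation $w=\lambda=\mathbf 1_{\{v\}}$. If $x(V)\le2$, return any single vertex. Otherwise, round every entry of $x$ down to a multiple of $1/n$. This retains at least half the total weight.

Next, repeat the following operation while $D>8$ and the vertices with $x(N[v])>D/2$ have total weight at most $\sigma x(V)/2$: set their weights to zero and halve $D$. Since $1-\sigma/2\ge2^{-\sigma}$, this does not decrease $x(V)/D^\sigma$.

Write $M$ for the final total weight. In terms of the original input,
$$\frac M{D^\sigma}\ge\frac{x_{\rm in}(V)}{2D_{\rm in}^\sigma}.\tag{3}$$
We have only decreased $x$, so any refutation of the current vector refutes the input.

If $D\le8$, return a maximal independent set of $G[W]$. Its size is at least $M/8$, which suffices by (3). Otherwise,
$$e(W)\ge\frac{\sigma M}{2}\left(\frac D2-2\right)\ge\frac\sigma8DM.$$
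Apply Theorem 4 to $G[W]$ with $\theta=\sigma/8$. From now on, neighbourhoods are taken in $G[W]$.

#### Step 2. A linear program

A *label* is a triple $S=(C_S,B_S,X_S)$ with
$$C_S\in\mathcal C,\qquad C_S\subseteq B_S\in\mathcal B,\qquad X_S\subseteq C_S,\qquad |X_S|\le h.$$

For the analysis, we assign labels to each $I\in\mathcal I_\ell(W)$. Consider a cell $C$ that meets $I$. Choose $B$ by applying (C3) to $I\cap C$, and put
$$R=I\cap C\cap\operatorname{tame}(B).$$
Then $1\le|R|\le m^\ell$, because $C\subseteq N(u_C)$. Choose $X\subseteq R$ of size at most $h$ such that, for all $v\in W$ and $B'\in\mathcal B$,
$$X\cap(N(v)\setminus B')=\emptyset\quad\Longrightarrow\quad |R\cap(N(v)\setminus B')|\le m^{\ell-1}.\tag{4}$$
Such a set exists by a union bound. Indeed, $h$ uniform samples from $R$ miss a given subset of size greater than $m^{\ell-1}$ with probability at most $e^{-h/m}\le1/(2n|\mathcal B|)$.

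For the label $S=(C,B,X)$ so chosen, put $R_S(I)=R$. For every label not chosen, put $R_S(I)=\emptyset$. Associate with $I$ the values
$$a_v=[v\in I],\qquad b_v=[v\in N[I]],\qquad z_S=[R_S(I)\ne\emptyset],$$
$$y_{S,v}=[v\in R_S(I)],\qquad r_{S,v,B}=[R_S(I)\cap(N(v)\setminus B)\ne\emptyset],$$
where $v\in W$ and $B\in\mathcal B$.

Call a linear constraint *valid* if these values satisfy it for every $I\in\mathcal I_\ell(W)$. The constraints $z,y,r\ge0$ are valid, as are the following.

* **(L1)** $\sum_{S:C_S=C}z_S\le b_{u_C}$ for each cell $C$.
* **(L2)** $\sum_S y_{S,v}\le a_v$ for each $v$, and $a(\bigcup\mathcal C)\le2\sum_{S,v}y_{S,v}$.
* **(L3)** $y_{S,v}=0$ unless $v\in C_S\cap\operatorname{tame}(B_S)$ and $v$ has no neighbour in $X_S$.
* **(L4)** $\sum_S r_{S,v,B}\le Lb_v$ whenever $v\in\operatorname{tame}(B)$.
* **(L5)** $z_S\le r_{S,v,B}$ whenever $X_S$ meets $N(v)\setminus B$.

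Constraint (L4) follows from (C2), because the nonempty sets $R_S(I)$ lie in distinct cells. The others follow directly from the construction. The algorithm can write down all these constraints without computing any set $R_S(I)$.

Now fix
$$a_v=x_v,\qquad b_v=4\qquad(v\in W),$$
and run round-or-cut in the unknowns $z,y,r$. Steps 3 and 4 describe its subroutine.

#### Step 3. The recursive instance

Suppose that $(z,y,r)$ satisfies the system. Write $y_S(U)=\sum_{v\in U}y_{S,v}$, and put
$$Y=\sum_S y_S(W),\qquad p_S=z_S+\frac{y_S(W)}{hD}.$$
Ignore labels with $p_S=0$. By (C1) and (L1)–(L3),
$$Y\ge\frac M{2L},\qquad |\mathcal C|\le\frac{2LY}{D},\qquad \sum_{S:C_S=C}p_S\le5\quad\text{for each cell }C.\tag{5}$$

For a pair $(S,v)$ with $y_{S,v}>0$ and a label $S'\ne S$, define the cost
$$\operatorname{cost}(S,v,S')=[v\in B_{S'}]+[X_{S'}\text{ meets }N(v)\setminus B_S]+\frac{r_{S',v,B_S}}{p_{S'}}+\frac{y_{S'}(N(v))}{Dp_{S'}}.$$
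We claim that
$$\sum_{S,v}y_{S,v}\sum_{S'\ne S}p_{S'}\operatorname{cost}(S,v,S')\le20L^2Y.\tag{6}$$
We bound the four terms in turn. Recall that $\sum_S y_{S,v}\le x_v$, and that $y_{S,v}>0$ implies $v\in\operatorname{tame}(B_S)$.

1. The first term contributes at most $\sum_{S'}p_{S'}x(B_{S'})\le5|\mathcal C|LD\le10L^2Y$.
2. For the second term, split $p_{S'}$ into its two summands. The summand $z_{S'}$ contributes at most $4LY$, by (L5) and (L4). Since $x(N[X_{S'}])\le hD$, the other summand contributes at most
$$\sum_{S'}\frac{y_{S'}(W)}{hD}\,x(N[X_{S'}])\le Y.$$
3. The third term contributes at most $4LY$, by (L4).
4. The fourth term contributes at most $Y$, since $\sum_{S'}y_{S'}(N(v))\le D$.

The total is at most $(10L^2+8L+2)Y$, which proves (6).

Put $\nu=1/(40L^2)$, and select each label $S$ independently with probability $\nu p_S$. Consider
$$\Phi=\sum_{S\text{ selected}}\ \sum_{v:\,y_{S,v}>0}\frac{y_{S,v}}{p_S}\Bigl(1-\sum_{\substack{S'\text{ selected}\\S'\ne S}}\operatorname{cost}(S,v,S')\Bigr).$$
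By (6),
$$\mathbb E\Phi\ge\nu Y-20\nu^2L^2Y=\frac{Y}{80L^2}.$$
The quantity $\Phi$ is a multilinear quadratic polynomial in the selection indicators. The method of conditional expectations therefore finds a selection with $\Phi\ge Y/(80L^2)$ deterministically.

*Keep* the pair $(S,v)$ if $S$ is selected, $y_{S,v}>0$, and its total cost over the other selected labels is less than 1. If $(S,v)$ is kept, then $S$ is the only selected label of its cell. Any other such label $S'$ would satisfy $v\in C_S\subseteq B_{S'}$ and give cost at least 1.

Thus each vertex $v$ is kept with at most one label, which we call $S(v)$. Let $W'$ be the set of kept vertices, and let $W'_S$ be those kept with label $S$. Define
$$x'_v=\frac{y_{S(v),v}}{p_{S(v)}}\quad(v\in W'),\qquad x'_v=0\quad(v\notin W').$$
Pairs that are not kept contribute at most zero to $\Phi$. Hence, by (5),
$$x'(V)\ge\Phi\ge\frac M{160L^3}.\tag{7}$$

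For $v\in W'$, the set $W'_{S(v)}$ has $x'$-weight at most $hD$, by the definition of $p_S$. The neighbours of $v$ with other labels have $x'$-weight at most $D$, by the fourth cost term. Therefore $x'(N[v])\le(h+1)D$.

Call $\mathrm{Round}(x',(h+1)D,\ell-1)$. If it returns an independent set, then by (7) and (3) its size is at least
$$\frac{M}{160L^3(h+1)^\sigma D^\sigma\kappa^\ell}\ge\frac{x_{\rm in}(V)}{D_{\rm in}^\sigma\kappa^{\ell+1}}.$$
In that case, announce success and return the set.

#### Step 4. A recursive refutation gives a cut

Suppose instead that the call returns an $(\ell-1)$-refutation $(w,\lambda)$ of $x'$. For each label $S$ with $W'_S\ne\emptyset$, consider the inequality
$$\sum_{v\in W'_S}w_v\,y_{S,v}\le\lambda(W'_S)\,z_S+\sum_{v\in W'\setminus W'_S}\lambda_v\,r_{S,v,B_{S(v)}}.\tag{8}$$

*Each inequality (8) is valid.* Let $I\in\mathcal I_\ell(W)$ and $R=R_S(I)$. If $R=\emptyset$, both sides are zero. Otherwise, put $J=R\cap W'_S$. We first show that $J\in\mathcal I_{\ell-1}(W')$.

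If $v\in W'_S$, then (L3) shows that $X_S$ misses $N(v)$. Applying (4) with $B'=\emptyset$ gives $|J\cap N(v)|\le m^{\ell-1}$.

Now let $v\in W'\setminus W'_S$. The label $S(v)$ is selected and differs from $S$. By the first cost term, $W'_S$ is disjoint from $B_{S(v)}$. Hence
$$J\cap N(v)\subseteq R\cap(N(v)\setminus B_{S(v)}).\tag{9}$$
The label $S$ is also selected, and $(S(v),v)$ was kept. By the second cost term, $X_S$ misses $N(v)\setminus B_{S(v)}$. So (4) and (9) again give $|J\cap N(v)|\le m^{\ell-1}$.

We may therefore apply the refutation to $J$, obtaining $w(J)\le\lambda(N[J])$. At the values associated with $I$, the left side of (8) equals $w(J)$. By (9), the right side is at least $\lambda(N[J])$. This proves validity.

*The current point violates some inequality (8).* Otherwise, divide each inequality by $p_S$ and sum over $S$. Using $z_S\le p_S$ and the third cost term gives
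$$w\cdot x'\le\sum_{v\in W'}\lambda_v\Bigl(1+\sum_{\substack{S\text{ selected}\\S\ne S(v)}}\frac{r_{S,v,B_{S(v)}}}{p_S}\Bigr)\le2\lambda(V).$$
This contradicts (1).

The subroutine returns a violated inequality (8). Its coefficients are integers of absolute value at most $2n^2$.

#### Step 5. Infeasibility gives a refutation

If round-or-cut never reaches success, it produces a system of valid constraints that is infeasible when $a=x$ and $b=4\cdot\mathbf 1$. All these constraints are homogeneous in $(a,b,z,y,r)$.

By Farkas' lemma and linear programming, we can compute a combination of them in which $z,y,r$ cancel. This gives a valid inequality
$$w\cdot a\le\lambda\cdot b\qquad\text{with}\qquad w\cdot x>4\lambda(W).$$
Here $\lambda\ge0$, because $b$ occurs only on the larger sides of (L1) and (L4). Validity means that $w(I)\le\lambda(N[I])$ for all $I\in\mathcal I_\ell(W)$.

Replace the negative entries of $w$ by zero. This preserves validity, since $\mathcal I_\ell(W)$ is closed under subsets, and it does not decrease $w\cdot x$. Applying validity to singletons gives $w_v\le\lambda(W)$. In particular, $\lambda\ne0$.

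Scale both vectors so that $\lambda(W)=2n$. Then round $w$ down and $\lambda$ up to integers. Validity is preserved, and all entries lie in $\{0,\dots,2n\}$. Since $x(V)\le2n$, the rounded vectors satisfy
$$w\cdot x>8n-2n=6n\ge2\lambda(W).$$
They form an $\ell$-refutation of $x$, which we return. ∎

### 3.3 Proof of Theorem 1

First examine all vertex sets of size at most $m$. This solves the problem exactly if $\alpha(G)\le m$.

For each integer $k$ with $m\le k\le n$, put $\ell=\lceil\log_m k\rceil$ and run round-or-cut on
$$\{x\in[0,1]^V:x(V)=k\}.$$
At a point $x$, call $\mathrm{Round}(x,k,\ell)$. If it returns an independent set, record the set and proceed to the next $k$. If it returns a refutation, add the violated inequality
$$w\cdot x\le\lambda(V).$$
If the system becomes infeasible, also proceed to the next $k$. Finally, output the largest independent set found.

Every independent set $I$ of size $k$ satisfies all the added inequalities, because $I\cap W\in\mathcal I_\ell(W)$ for every $W$. So when $k=\alpha(G)\ge m$, the system cannot become infeasible. Since $\ell+1\le3\log_m k$, we obtain an independent set of size at least
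$$\frac{k^{1-\sigma}}{\kappa^{\ell+1}}\ge k^{\,1-\sigma-3\log\kappa/\log m}=k^{\,1-O(\log\log m/\log m)}.$$

It remains to bound the running time. Each program in Step 2 has at most
$$Q=n^{O(h+\log n)}=2^{O(m\log^3 n)}$$
variables and initial constraints. After the rounding in Step 1, the entries of $x$ have $O(\log n)$ bits. The coefficients of all cuts also have $O(\log n)$ bits.

Consequently, encoding lengths do not compound through the recursion. Every vector passed to a recursive call has encoding length $Q^{O(1)}$. The parameter $D$ is only halved or multiplied by $h+1$, and always has $O(\log^2 n)$ bits.

Each invocation therefore uses $Q^{O(1)}$ time of its own and makes $Q^{O(1)}$ recursive calls. The recursion depth is $O(\log n)$, so the total time is $2^{O(m\log^4 n)}$. ∎

## 4. Consequences and lower bounds

**Proof of Corollary 2.** If $\mathcal F$ contains a forest, apply Theorem 1 with $m=\max(4,\lceil\log n\rceil)$.

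Otherwise, by [5] or [4, Theorem 2], there is $\mu>0$ such that an $n^\mu$-approximation in $\mathcal F$-free graphs is NP-hard under randomized polynomial-time reductions. A quasi-polynomial-time $n^{o(1)}$-approximation would then place NP in randomized quasi-polynomial time. ∎

**Proof of Proposition 3.** In the given component of $H$, keep only one leaf from each set of leaves with a common neighbour. The resulting induced subtree $T$ has at least four leaves and no twins. We use three known facts.

* Since $T$ is neither a path nor a subdivided claw, there is $g>1$ such that distinguishing $\alpha(G)\ge k$ from $\alpha(G)\le k/g$ is NP-hard for $T$-free graphs. This is the gap form of the APX-hardness in [1, 15]; see also [5, Theorem 1].
* If a connected triangle-free graph $T$ has no twins, lexicographic products of $T$-free graphs are $T$-free [8].
* The independence number is multiplicative under lexicographic products [10].

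Suppose that the claimed approximation exists, with running time $2^{O((\log n)^C)}$ for some $C\ge1$. Fix $\eta>0$. Given a $T$-free graph on $n_0$ vertices, take its $s$-th lexicographic power, where $s=\lceil n_0^\eta\rceil$.

This power is $H$-free, has $n=n_0^s$ vertices, and has gap $g^s$. Since $\log\log n\ge\eta\log n_0$, the approximation ratio is $2^{o(s)}$. For large $n_0$, the algorithm therefore decides the original gap problem in time $2^{O((n_0^\eta\log n_0)^C)}$. As $\eta$ is arbitrary, the stated inclusion follows. ∎

**Corollary 9.** For every forest $H$, both Maximum Weight Independent Set and Minimum Colouring in $H$-free graphs have $n^{O(\log\log\log n/\log\log n)}$-approximations running in time $2^{O(\log^5 n)}$.

*Proof.* For the weighted problem, discard vertices lighter than $1/(2n)$ times the maximum weight. This loses at most half the optimum. Divide the remaining vertices into $O(\log n)$ classes whose weights differ by at most a factor 2. Apply Theorem 1 to each class and return the heaviest result.

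For colouring, repeatedly remove an independent set found by Theorem 1, as in the greedy algorithm for Set Cover. Each reduction loses a factor $O(\log n)$, which is absorbed in the stated ratio. ∎

## 5. Open problems

1. Can a ratio $n^\varepsilon$, for every $\varepsilon>0$, be achieved in polynomial time whenever a forest is excluded?
2. Can the factor $\log\log\log n$ be removed from the exponent? It comes from applying Theorem 4 with $\theta$ of order $1/\log m$ rather than a constant.
3. Which of the forests not covered by Proposition 3 admit a constant-factor approximation?
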